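\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{fact}[thm]{Fact}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cM{{\mathcal M}}
\def\cZ{{\mathcal Z}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}
\def\Gr{\operatorname{Gr}}
\def\val{\operatorname{val}}

\begin{document}

\title{Str\"omberg's theorem holds for equiangular directions in $\R^n$ for every $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Str\"omberg showed that the maximal average along segments in $H$ equally spaced directions of the plane has $L^2$ norm polynomial in $\log H$. In $\R^n$ the critical space is expected to be $L^n$. We prove that for the directions whose spherical coordinates are multiples of $2\pi/H$ the $L^n$ norm is $O(H^\eps)$, in every dimension. This gives the sharp power of $H$ for all $1<p<\infty$. The segments have zero thickness and arbitrary length. The proof combines the recent Kakeya maximal estimate for tubes~\cite{OpenAI} with a count of approximate solutions of exponential equations, obtained by the Bombieri--Pila determinant method. More generally, we prove $L^{n-k+1}$ bounds for any family of $k$-flats whose Pl\"ucker vectors are sums of boundedly many exponentials of grid points. The problem for arbitrary finite sets of directions is not settled here.
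\end{abstract}

\section{Introduction}

Besicovitch~\cite{Bes} constructed null sets containing a unit segment in every direction. Because of such sets, the maximal average of a function along all segments is unbounded on $L^p(\R^n)$ for every finite $p$. If only finitely many directions are allowed then it is bounded, and one asks how its norm grows. We write $\Gr(\R^n,k)$ for the set of $k$-dimensional subspaces of $\R^n$, and we identify a direction with the line it spans.

\begin{define}[Maximal averages along flats]
For $\Omega\subseteq\Gr(\R^n,k)$ and $f:\R^n\to\C$ we let
$$\cM_\Omega f(x)=\sup_{V\in\Omega}\ \sup_{r>0}\ \frac1{|B_V(r)|}\int_{B_V(r)}|f(x+y)|\,dy,$$
where $B_V(r)$ is the ball of radius $r$ about the origin in $V$.
\end{define}

Str\"omberg~\cite{Str} bounded this operator on $L^2(\R^2)$ by a power of $\log H$ when $\Omega$ consists of the directions at angles $2\pi j/H$. Katz~\cite{Katz} later did the same for any $H$ directions in the plane. In higher dimensions Str\"omberg's set has the following analogue.

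\begin{define}[Equiangular directions]
For $n\ge2$ and a positive integer $H$, let $\Omega_H$ be the set of directions
$$(\cos\theta_1,\ \sin\theta_1\cos\theta_2,\ \dots,\ \sin\theta_1\cdots\sin\theta_{n-2}\cos\theta_{n-1},\ \sin\theta_1\cdots\sin\theta_{n-1})$$
with $\theta_1,\dots,\theta_{n-1}\in\frac{2\pi}H\Z$.
\end{define}

This set has at most $H^{n-1}$ elements, and every direction is within $O(1/H)$ of one of them. We determine the power of $H$ in the norm of its maximal operator.

\begin{thm}\label{thm:equi}
For $n\ge2$, $1<p<\infty$ and $\eps>0$ we have
$$\|\cM_{\Omega_H}f\|_{L^p(\R^n)}\le C_{n,p,\eps}\,H^{\max(n/p-1,\,0)+\eps}\,\|f\|_{L^p(\R^n)}.$$
The exponent $\max(n/p-1,0)$ cannot be lowered.
\end{thm}

For $p=2$ the sharp power for uniformly distributed directions in $\R^n$ is due to Barrionuevo~\cite{Bar}. Essentially sharp $L^2$ bounds for arbitrary directions at a single scale were proved by Demeter~\cite{Dem} in $\R^3$ and by Di Plinio and Parissis~\cite{DP21} in all dimensions; see also~\cite{KP} and the survey~\cite{DP26}. The critical case $p=n$ lies deeper, because it implies the Kakeya maximal conjecture. That conjecture concerns tubes of length $1$ and radius $\delta$. It was recently proved in all dimensions in a manuscript of OpenAI~\cite{OpenAI} (see~\cite{Wang} for an exposition of the method). We use it as a black box.

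A bound for tubes says nothing about frequencies much larger than $1/\delta$, whereas segments see all frequencies. This gap between thick and thin averages is discussed in~\cite{DP21}. A similar gap occurs in the problem of $(n,k)$-Besicovitch sets. There Bourgain~\cite{Bou} and Oberlin~\cite{Obe} close it with the Fourier decay supplied by an extra dimension of averaging, and Dhar~\cite{Dhar} combines that decay with Kakeya bounds at every scale to exclude $(n,2)$-Besicovitch sets in $\Z_p^n$. For finitely many directions there is no such decay. What replaces it in this paper is the transcendence of the exponential function.

In terms of sets, Theorem~\ref{thm:equi} gives the following.

\begin{thm}\label{thm:sets}
Let $E,F\subseteq\R^n$ be Borel sets and $\lambda\in(0,1]$. Suppose every point of $F$ is the midpoint of a segment with direction in $\Omega_H$ which has at least a fraction $\lambda$ of its length in $E$. Then $|E|\ge c_{n,\eps}H^{-\eps}\lambda^n|F|$.
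\end{thm}

The expected general statement is the full analogue of Katz's theorem.

\begin{conjecture}\label{conj}
For every set $\Omega$ of $N$ directions in $\R^n$ and every $\eps>0$, the norm of $\cM_\Omega$ on $L^n(\R^n)$ is at most $C_{n,\eps}N^\eps$.
\end{conjecture}

We do not prove this conjecture. Our method needs the special form of the directions described next, and it does not apply to an arbitrary $1/H$-net.

\subsection{Maximal operator bounds for flats}

A Pl\"ucker vector of $V\in\Gr(\R^n,k)$ is the wedge product of a basis of $V$. We write $\Z[i]$ for the Gaussian integers.

\begin{define}[Exponential families]
Let $m\ge1$, $R\ge1$ and $0<h\le1/2$. A set $\Omega\subseteq\Gr(\R^n,k)$ is {\em $(m,R,h)$-exponential} if there are $w_1,\dots,w_m\in\bigwedge^k\C^n$ such that every $V\in\Omega$ has a Pl\"ucker vector of the form
$$e^{z_1}w_1+\dots+e^{z_m}w_m,\qquad z_j\in h\Z[i],\quad|z_j|\le R.$$
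\end{define}

The set $\Omega_H$ is of this form with $m=3^{n-1}$, $R=2\pi n$ and $h=2\pi/H$, as one sees by expanding the sines and cosines. So is the set of directions $(e^{ha_1},\dots,e^{ha_n})$ with integers $0\le a_j\le1/h$. For general $k$, parametrize $SO(n)$ by a fixed product of $\binom n2$ rotations of coordinate planes, restrict all angles to $\frac{2\pi}H\Z$, and apply these rotations to $\R^k$. The resulting {\em equiangular $k$-flats} form an exponential family with $h=2\pi/H$, and they are $O(1/H)$-dense in $\Gr(\R^n,k)$.

Theorems~\ref{thm:equi} and~\ref{thm:sets} are consequences of our main theorem.

\begin{thm}[$L^{n-k+1}$ bound for exponential families]\label{thm:main}
Let $1\le k<n$, $n-k+1\le p<\infty$ and $\eps>0$. For every $(m,R,h)$-exponential $\Omega\subseteq\Gr(\R^n,k)$ we have
$$\|\cM_\Omega f\|_{L^p(\R^n)}\le C\,h^{-\eps}\,\|f\|_{L^p(\R^n)},$$
where $C$ depends only on $n,p,m,R$ and $\eps$. For the equiangular $k$-flats the conclusion fails for every $p<n-k+1$.
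\end{thm}

The constant does not depend on the vectors $w_j$. Maximal averages along subspaces were studied in $L^2$ in~\cite{DP22}.

The arithmetic input is the following count. It is close to Habegger's theorem~\cite{Hab} on rational points near definable sets, which builds on the work of Bombieri--Pila~\cite{BP} and Pila--Wilkie~\cite{PW}. We give a direct proof of the form we need. That proof is by contradiction, so our constants are not effective.

\begin{thm}[Approximate solutions of exponential equations]\label{thm:count}
Let $m\ge2$ and $R,A,\eps>0$. There is a constant $C$ with the following property. For all $0<h\le1/2$ and all $c_1,\dots,c_m\in\C$ with $|c_j|\le1$, there are at most $Ch^{-\eps}$ points $z\in(h\Z[i])^m$ which satisfy $z_1=0$, $|z_j|\le R$ for all $j$, and
$$\Big|\sum_{j=1}^mc_je^{z_j}\Big|\le h^C,\qquad\Big|\sum_{j\in J}c_je^{z_j}\Big|\ge h^A\quad\text{for all }\emptyset\ne J\subsetneq\{1,\dots,m\}.$$
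\end{thm}

\subsection{Proof overview}

Consider unit segments with directions $v=\sum_je^{z_j}w_j$, and let $\eta=h^C$ for a large constant $C$. Frequencies below $1/\eta$ are handled by the bound for tubes of radius $\eta$. That bound loses only $\eta^{-\eps}$, so $C$ may be as large as we like.

At a frequency $\xi$ above $1/\eta$, the average in direction $v$ vanishes unless $|\xi\cdot v|\le\eta|\xi|$. If each $\xi$ satisfied this for only $h^{-\eps}$ directions, orthogonality would finish the proof. This is false: a single hyperplane can contain about $H^{n-2}$ directions of $\Omega_H$. However, for a unit vector $\xi$ the condition reads
$$\Big|\sum_j(\xi\cdot w_j)e^{z_j}\Big|\le h^C,$$
and Theorem~\ref{thm:count} says that it can have many solutions only because of vanishing subsums. We pass to a minimal vanishing subsum, with index set $I$. Then $\xi$ determines the differences $z_j-z_{j'}$ for $j,j'\in I$ up to $h^{-\eps}$ choices.

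We now group the directions by these differences. Different groups are almost orthogonal. Within one group the terms indexed by $I$ merge into a single term, so we can induct on $m$. The possible sets $I$ are combined by inclusion--exclusion, in the manner of Parcet and Rogers~\cite{PR}.

\subsection{Organization}

Section~\ref{sec:prelim} collects facts about Fourier multipliers, tubes and non-archimedean analysis. Section~\ref{sec:count} proves Theorem~\ref{thm:count}, and Section~\ref{sec:main} proves the remaining theorems. The appendix derives the form of the tube estimate which we use.

\section{Preliminaries}\label{sec:prelim}

\subsection{Facts about Fourier multipliers}

We write $b(D)$ for the operator with multiplier $b$, and $\cM$ for the Hardy--Littlewood maximal operator. For $v\in\R^n$ we let
$$\cM_vf(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x+tv)|\,dt.$$
This operator is unchanged when $v$ is multiplied by a non-zero scalar. It is bounded on $L^p$ for $p>1$, uniformly in $v$.

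Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$. For a real-linear map $\ell:\R^n\to\C$ and $\tau>0$ we let
$$\chi_{\ell,\tau}(\xi)=\chi\left(\frac{|\ell(\xi)|^2}{\tau^2|\xi|^2}\right).$$
It equals $1$ when $|\ell(\xi)|\le\tau|\xi|$ and $0$ when $|\ell(\xi)|\ge2\tau|\xi|$.

\begin{lem}\label{lem:cutoff}
For $1<q<\infty$ the operators $\chi_{\ell,\tau}(D)$ are bounded on $L^q(\R^n)$, uniformly in $\ell$ and $\tau$.
\end{lem}
\begin{proof}
After a rotation the multiplier is $\chi(\rho)$, where $\rho=\sum a_j\xi_j^2/\sum\xi_j^2$ and $a_j\ge0$. Applying a product of operators $\xi_j\partial_j$ to the numerator or to the denominator gives a function bounded by a constant times the original one. Hence the same holds for $\rho$. As $\chi$ is supported in $[0,4]$, all these derivatives of $\chi(\rho)$ are bounded independently of the $a_j$. The Marcinkiewicz multiplier theorem completes the proof.
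\end{proof}

\begin{lem}\label{lem:overlap}
Let $2\le p\le q<\infty$. Let $b_1,\dots,b_N:\R^n\to[0,1]$ be multipliers with $L^q$ norm at most $C_q$, such that at most $B$ of them are non-zero at any $\xi\ne0$. Then
$$\Big(\sum_{a=1}^N\|b_a(D)f\|_p^p\Big)^{1/p}\le\max(B^{1/2},C_qN^{1/q})\,\|f\|_p.$$
\end{lem}
\begin{proof}
The map $f\mapsto(b_a(D)f)_a$ has norm at most $B^{1/2}$ from $L^2$ to $\ell^2L^2$ by Plancherel's theorem. It has norm at most $C_qN^{1/q}$ from $L^q$ to $\ell^qL^q$. Now apply Riesz--Thorin interpolation.
\end{proof}

\subsection{Maximal bounds for tubes}

For $0<\delta\le1$, let $\mathcal K_\delta f(x)$ be the supremum of the averages of $|f|$ over tubes of length $1$ and radius $\delta$ centered at $x$.

\begin{thm}[Nikodym maximal estimate]\label{thm:nik}
For $n\ge2$, $p\ge n$ and $\eps>0$ we have $\|\mathcal K_\delta f\|_p\le C_{n,p,\eps}\delta^{-\eps}\|f\|_p$.
\end{thm}

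For $n=2$ this is due to C\'ordoba~\cite{Cor}. For general $n$ the Kakeya maximal estimate is proved in~\cite[Section~9]{OpenAI}, and Tao~\cite{Tao} showed that it is equivalent to the case $p=n$ of Theorem~\ref{thm:nik}. Larger $p$ follow by interpolation with $L^\infty$.

Fix an even Schwartz function $\psi\ge0$ on $\R$ with $\psi\ge1$ on $[-1,1]$ and $\hat\psi$ supported in $[-1,1]$. We let
$$T_{v,r}f(x)=\int_\R f(x-rtv)\psi(t)\,dt,$$
which has multiplier $\hat\psi(r\,v\cdot\xi)$. For continuous $f$ we have
\begin{equation}\label{eq:smooth}
|T_{v,r}f|\le C\cM_vf,\qquad\cM_vf\le C\sup_{r\in2^\Z}T_{v,r}|f|.
\end{equation}
Let $P_\kappa$ be the operator with multiplier $\chi(|\xi|^2/\kappa^2)$. The next statement is a standard consequence of Theorem~\ref{thm:nik}. We prove it in the appendix.

\begin{thm}[Low frequencies at all scales]\label{thm:low}
Let $2\le n\le p<\infty$, $L\ge1$ and $\eps>0$, and let $\eta\le1/2$ be a power of $2$. Then
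$$\Big\|\sup_{|v|\le L}\ \sup_{r\in2^\Z}|T_{v,r}P_{1/(r\eta)}f|\Big\|_p\le C_{n,p,L,\eps}\,\eta^{-\eps}\|f\|_p.$$
\end{thm}

\subsection{Facts about a non-archimedean field}\label{sec:field}

Let $h_\nu\in(0,1/2]$ be a sequence tending to $0$, and let $\cU$ be a non-principal ultrafilter on $\mathbb N$. For a complex sequence $a=(a_\nu)$ we let
$$\val(a)=\lim_\cU\frac{\log|a_\nu|}{\log h_\nu}\in[-\infty,\infty].$$
Let $K$ be the ring of sequences with $\val>-\infty$, modulo the ideal of sequences with $\val=\infty$. This is Robinson's field of asymptotic numbers~\cite{LR}. It carries the non-archimedean absolute value $\|a\|=2^{-\val(a)}$. Non-zero integers have absolute value $1$. The class $h^\delta$ of $(h_\nu^\delta)$ has absolute value $2^{-\delta}$.

The field $K$ is algebraically closed, since the roots of a monic polynomial can be chosen term by term. It is also complete. Indeed, elements with $\val(a^{(j)})>j$ for $j\ge1$ have representatives with $|a^{(j)}_\nu|\le h_\nu^j$ for all $\nu$, and these can be summed term by term. If $\|a\|<1$ then Taylor's theorem shows that the class of $(e^{a_\nu})$ is $\exp(a)=\sum_ja^j/j!$.

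The Tate algebra $\T=K\langle u_1,\dots,u_m\rangle$ consists of the power series whose coefficients tend to $0$. The norm of such a series is the largest absolute value of a coefficient. We use the following facts from~\cite[Chapters 5--7]{BGR}.

\begin{fact}[Noether normalization]\label{fact:tate}
The ring $\T$ is Noetherian. Its completion at a point $u^*\in K^m$ with all $\|u^*_j\|\le1$ is $K[[u-u^*]]$. If $\mathcal B$ is a non-zero quotient of $\T$ with Krull dimension $s$, then there are $y_1,\dots,y_s\in\T$ of norm at most $1$ such that $\mathcal B$ is a finite module over $K\langle y_1,\dots,y_s\rangle$. If $\mathcal B$ is a domain, then all its maximal ideals have height $s$.
\end{fact}

We also need a classical special case of Ax's theorem~\cite{Ax}.

\begin{lem}\label{lem:ax}
Let $a_1,\dots,a_r\in tK[[t]]$ be distinct, and suppose that the field $E=K(a_1,\dots,a_r)$ has transcendence degree at most $1$ over $K$. Then $\exp(a_1),\dots,\exp(a_r)$ are linearly independent over $E$.
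\end{lem}
\begin{proof}
We may assume $r\ge2$. Then $E$ contains a non-constant $x$, and it is the function field of a smooth projective curve over $K$. The derivation $\partial=(dx/dt)^{-1}d/dt$ of $K((t))$ maps $E$ to itself.

Suppose there is a linear relation, and take a shortest one. After renumbering and dividing by one term it reads $1+\sum_{j\ge2}f_j\exp(a_j-a_1)=0$, with $f_j\in E$ and $f_2\ne0$. Applying $\partial$ gives a shorter relation, so all its coefficients vanish. In particular
$$d(a_2-a_1)=-df_2/f_2$$
as differentials on the curve. The right side has only simple poles. The left side has a pole of order at least $2$ at any pole of the non-constant function $a_2-a_1$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

We use the determinant method of~\cite{BP}. Replacing smooth parametrizations by finite projections in that method is an idea of Binyamini and Novikov~\cite{BN}.

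Suppose the theorem fails for some $m,R,A,\eps$. Taking $C=\nu=1,2,\dots$ gives numbers $h_\nu$, coefficients $c_{j,\nu}$, and sets $S_\nu$ of solutions with $|S_\nu|>\nu h_\nu^{-\eps}$. The grid has at most $(2R/h_\nu+1)^{2m}$ points, so $h_\nu\to0$. Let $K$ be the field of Section~\ref{sec:field}.

Call a sequence $T=(T_\nu)$ of non-empty subsets $T_\nu\subseteq S_\nu$ {\em large} if
$$\gamma(T)=\lim_\cU\frac{\log|T_\nu|}{\log(1/h_\nu)}>0.$$
The sequence $(S_\nu)$ is large. Let $[T]\subseteq K^m$ be the set of classes of sequences with $z_\nu\in T_\nu$. Distinct grid points are at distance at least $h_\nu$, so $[T]$ is infinite when $T$ is large.

The Zariski topology is Noetherian, so we can choose a large $T$ for which the Zariski closure $Y$ of $[T]$ is minimal under inclusion. Let $d=\dim Y$. Then $d\ge1$. Put $\delta=\gamma(T)/(8m)$. We can cover $T_\nu$ by $O(h_\nu^{-4m\delta})$ sets of diameter at most $h_\nu^{2\delta}$, and we replace $T_\nu$ by its largest intersection with one of them. The new $T$ is still large, and by minimality $[T]$ is still Zariski dense in $Y$.

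Fix $z^0\in[T]$ and introduce coordinates $u=h^{-\delta}(z-z^0)$. On $[T]$ we have $\|u_j\|\le\rho$ for all $j$, where $\rho=2^{-\delta}<1$. Let $b_j\in K$ be the class of $(c_{j,\nu}e^{z^0_{j,\nu}})$, and let
$$F=\sum_{j=1}^mb_j\exp(h^\delta u_j)\in\T.$$
By the definition of $S_\nu$, at each point of $[T]$ the sum $F$ is zero and none of its non-empty proper subsums is zero. Let $I_Y\subseteq K[z]\subseteq\T$ be the ideal of $Y$, and let $\mathcal A=\T/(I_Y,F)$. Every point of $[T]$ defines a maximal ideal of $\mathcal A$.

\begin{claim}\label{claim:dim}
The local ring of $\mathcal A$ at any $z^*\in[T]$ has dimension at most $d-1$.
\end{claim}
\begin{proof}
Suppose not. Then its completion $K[[z-z^*]]/(I_Y,F)$ has dimension at least $d$. Choose $d-1$ hyperplanes through $z^*$ whose intersection $Y'$ with $Y$ has dimension at most $1$. By Krull's principal ideal theorem, the quotient of the completion by their equations still has dimension at least $1$. It therefore has a quotient which is a one-dimensional complete local domain. The normalization of this domain is $K[[t]]$.

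We obtain series $z_j(t)=z_j^*+a_j(t)$, with $a_j\in tK[[t]]$ not all zero, which satisfy the equations of $Y'$ and also
$$\sum_{j=1}^mb_j^*\exp(a_j(t))=0.$$
Here $b_j^*$ is the value at $z^*$ of the $j$th term of $F$. As $\dim Y'\le1$, the $a_j$ generate a field of transcendence degree at most $1$. Lemma~\ref{lem:ax} shows that the $b_j^*$ with $a_j=0$ add up to zero. The set of these $j$ is proper. It contains $1$, since $z_1$ vanishes on $Y$. So a non-empty proper subsum of $F$ vanishes at $z^*$, which is a contradiction.
\end{proof}

Let $\mathcal B$ be the quotient of $\mathcal A$ by the intersection of those minimal primes which lie in the maximal ideal of some point of $[T]$. Evaluation at any point of $[T]$ factors through $\mathcal B$. By Claim~\ref{claim:dim} and the last part of Fact~\ref{fact:tate}, $\mathcal B$ has dimension $s\le d-1$.

Choose $y_1,\dots,y_s$ as in Fact~\ref{fact:tate}. After subtracting constants we may assume that they vanish at $u=0$. Then $\|y_j\|\le\rho$ at every point of $[T]$. Let $g_1=1,g_2,\dots,g_G$ generate $\mathcal B$ over $K\langle y\rangle$. Multiplication by a coordinate $z_j$ is described by a $G\times G$ matrix over $K\langle y\rangle$. Choose $\Gamma\ge1$ which bounds the norms of the entries of these matrices, and also the values of the $g_l$ on $[T]$. Then every monomial can be written in $\mathcal B$ as
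\begin{equation}\label{eq:monomial}
z^\alpha=\sum_{l=1}^G\ \sum_{\beta\in\Z_{\ge0}^s}f_{\alpha l\beta}\,g_ly^\beta,\qquad f_{\alpha l\beta}\in K,\quad\|f_{\alpha l\beta}\|\le\Gamma^{|\alpha|}.
\end{equation}

Fix a positive integer $B$ with $\Gamma^2\rho^{B/2}<1/2$, and let $D$ be a large integer. Choose monomials $z^{\alpha_1},\dots,z^{\alpha_M}$ which form a basis for the polynomials of degree at most $D$ restricted to $Y$. Since $\dim Y=d$ we have $M\ge\binom{D+d}d$. Since $[T]$ is dense in $Y$, there are points $z^1,\dots,z^M\in[T]$ with
$$\Delta=\det\big((z^b)^{\alpha_a}\big)_{1\le a,b\le M}\ne0.$$
The $\nu$th term of $\Delta$ lies in $h_\nu^{\sum|\alpha_a|}\Z[i]$, and it is non-zero for $\cU$-almost all $\nu$. This gives
\begin{equation}\label{eq:liouville}
\|\Delta\|\ge2^{-DM}.
\end{equation}

On the other hand, \eqref{eq:monomial} writes each row of the matrix as a convergent combination of the vectors $(g_ly^\beta(z^b))_{b\le M}$. The entries of such a vector have absolute value at most $\Gamma\rho^{|\beta|}$. When we expand $\Delta$ multilinearly, only terms with $M$ distinct pairs $(l,\beta)$ survive. At most $G(BD)^s$ pairs have $|\beta|<BD$. Because $s<d$, this is at most $M/2$ once $D$ is large. So in each surviving term the numbers $|\beta|$ add up to at least $BDM/2$. By the ultrametric inequality,
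$$\|\Delta\|\le\Gamma^{(D+1)M}\rho^{BDM/2}\le(\Gamma^2\rho^{B/2})^{DM}<2^{-DM}.$$
This contradicts \eqref{eq:liouville} and proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first treat lines. For $w\in\C^n$ and $\xi\in\R^n$, the product $\xi\cdot w$ is the bilinear one.

\begin{prop}\label{prop:lines}
Let $2\le p<\infty$, $n\le p$ and $w_1,\dots,w_m\in\C^n$. Let $0<h\le1/2$, and let $\cZ$ be a set of points $z\in(h\Z[i])^m$ with $|z_j|\le R$ for which $v(z)=\sum_je^{z_j}w_j$ is real. Then for every $\eps>0$,
$$\Big\|\sup_{z\in\cZ}\cM_{v(z)}f\Big\|_{L^p(\R^n)}\le C_{p,m,R,\eps}\,h^{-\eps}\|f\|_{L^p(\R^n)}.$$
\end{prop}

\begin{proof}
We induct on $m$, for all $n\le p$ at once. If $m=1$ then all the $v(z)$ lie on one line and there is nothing to prove. Let $m\ge2$. We have $|\cZ|\le Ch^{-2m}$. So we may assume that $h\le e^{-R}/(2m)$, and that $f\ge0$ is smooth with compact support.

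All the $v(z)$ lie in the span of the real and imaginary parts of the $w_j$. By Fubini's theorem we may assume that this span is $\R^n$, and we may assume that $n\ge2$. A linear change of variables does not change the operator norm, so we may also assume
\begin{equation}\label{eq:normal}
\sum_{j=1}^m|\xi\cdot w_j|^2=|\xi|^2\qquad\text{for all }\xi\in\R^n.
\end{equation}
In particular $|v(z)|\le e^R\sqrt m$.

Let $A_0=1$. Given $A_l$, choose $A_{l+1}\ge A_l+1$ so that $A_{l+1}-1$ is at least the constant of Theorem~\ref{thm:count} for the parameters $(m',2R,A_l+1,\eps)$, for every $2\le m'\le m$. Put $\tau_l=h^{A_l}$ for $0\le l\le2^m$. Let $\eta$ be the largest power of $2$ which is at most $\tau_{2^m}$.

Let $\mathcal I$ be the set of pairs $(I,l)$ with $I\subseteq\{1,\dots,m\}$, $|I|\ge2$ and $0\le l<2^m$. For such a pair and $J\subseteq I$ we let
$$\partial_Iz=(z_j-z_{\min I})_{j\in I},\qquad\ell_J(\xi)=\sum_{j\in J}e^{z_j-z_{\min I}}\,\xi\cdot w_j,$$
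and we define the multiplier
$$b_{I,l,z}=\chi_{\ell_I,\,e^R\tau_{l+1}}\prod_{\emptyset\ne J\subsetneq I}\big(1-\chi_{\ell_J,\,e^{-R}\tau_l/2}\big).$$
It depends on $z$ only through $\partial_Iz$.

\begin{claim}\label{claim:few}
For fixed $(I,l)$ and $\xi\ne0$, there are at most $Ch^{-\eps}$ values of $\partial_Iz$ for which $b_{I,l,z}(\xi)\ne0$.
\end{claim}
\begin{proof}
We may assume $|\xi|=1$. If $b_{I,l,z}(\xi)\ne0$ then
$$|\ell_I(\xi)|\le2e^R\tau_{l+1}\le h^{A_{l+1}-1},\qquad|\ell_J(\xi)|\ge e^{-R}\tau_l/2\ge h^{A_l+1}$$
for all $\emptyset\ne J\subsetneq I$. Apply Theorem~\ref{thm:count} to $\partial_Iz$ with $c_j=\xi\cdot w_j$. These coefficients satisfy $|c_j|\le1$ by \eqref{eq:normal}.
\end{proof}

\begin{claim}\label{claim:cover}
If $\xi\ne0$ and $|\xi\cdot v(z)|\le\eta|\xi|$, then $b_{I,l,z}(\xi)=1$ for some $(I,l)\in\mathcal I$.
\end{claim}
\begin{proof}
Assume $|\xi|=1$, and let $s_J=\sum_{j\in J}e^{z_j}\xi\cdot w_j$. There are $2^m-1$ non-empty sets $J$. So for some $0\le l<2^m$ no $|s_J|$ lies in $(\tau_{l+1},\tau_l]$. Call a non-empty $J$ {\em small} if $|s_J|\le\tau_{l+1}$.

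The full set $\{1,\dots,m\}$ is small. If $J\subsetneq J'$ are both small, then $|s_{J'\setminus J}|\le2\tau_{l+1}\le\tau_l$, so $J'\setminus J$ is small. Hence the full set is a disjoint union of minimal small sets. By \eqref{eq:normal} some index $j$ has $|s_{\{j\}}|\ge e^{-R}m^{-1/2}>\tau_l$. Let $I$ be a minimal small set containing this $j$. Then $|I|\ge2$. Moreover $|\ell_I(\xi)|\le e^R\tau_{l+1}$, and $|\ell_J(\xi)|>e^{-R}\tau_l$ for $\emptyset\ne J\subsetneq I$. So $b_{I,l,z}(\xi)=1$.
\end{proof}

For non-empty $\Pi\subseteq\mathcal I$ let $b_{\Pi,z}=\prod_{(I,l)\in\Pi}b_{I,l,z}$. By Claim~\ref{claim:cover} we have
\begin{equation}\label{eq:inclexcl}
\sum_{\emptyset\ne\Pi\subseteq\mathcal I}(-1)^{|\Pi|+1}b_{\Pi,z}(\xi)=1-\prod_{(I,l)\in\mathcal I}\big(1-b_{I,l,z}(\xi)\big)=1\qquad\text{when }|\xi\cdot v(z)|\le\eta|\xi|.
\end{equation}

By \eqref{eq:smooth} it suffices to bound the supremum of $T_{v(z),r}f$ over $z\in\cZ$ and $r\in2^\Z$. We split
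$$T_{v(z),r}f=T_{v(z),r}P_{1/(r\eta)}f+T_{v(z),r}(1-P_{1/(r\eta)})f.$$
Theorem~\ref{thm:low}, with $\eps/A_{2^m}$ in place of $\eps$, shows that the first term contributes at most $Ch^{-\eps}\|f\|_p$.

The multiplier of the second term is supported where $|\xi|\ge1/(r\eta)$ and $|\xi\cdot v(z)|\le1/r$. There we have $|\xi\cdot v(z)|\le\eta|\xi|$, so we can insert \eqref{eq:inclexcl}. Using \eqref{eq:smooth} and the bound $|(1-P_\kappa)g|\le C\cM g$ for continuous $g$, we get
\begin{equation}\label{eq:high}
|T_{v(z),r}(1-P_{1/(r\eta)})f|\le C\sum_{\emptyset\ne\Pi\subseteq\mathcal I}\cM_{v(z)}\big(\cM b_{\Pi,z}(D)f\big).
\end{equation}

Fix $\Pi$. Divide $\cZ$ into classes according to the values of $\partial_Iz$ for all $(I,l)\in\Pi$. The multiplier $b_{\Pi,z}$ is the same for all $z$ in a class $\mathcal C$, and we call it $b_{\mathcal C}$. Pick one $(I,l)\in\Pi$. On $\mathcal C$ we have
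$$v(z)=e^{z_{\min I}}w_{\mathcal C}+\sum_{j\notin I}e^{z_j}w_j,\qquad w_{\mathcal C}=\sum_{j\in I}e^{z_j-z_{\min I}}w_j,$$
and $w_{\mathcal C}$ does not depend on $z\in\mathcal C$. This expression has at most $m-1$ terms. The induction hypothesis is uniform in the vectors $w_j$, so it gives
$$\Big\|\sup_{z\in\cZ}\cM_{v(z)}\big(\cM b_{\Pi,z}(D)f\big)\Big\|_p^p\le\sum_{\mathcal C}\Big\|\sup_{z\in\mathcal C}\cM_{v(z)}\big(\cM b_{\mathcal C}(D)f\big)\Big\|_p^p\le Ch^{-p\eps}\sum_{\mathcal C}\|b_{\mathcal C}(D)f\|_p^p.$$

There are at most $Ch^{-2m}$ classes. By Claim~\ref{claim:few} and $|\Pi|\le4^m$, at most $Ch^{-4^m\eps}$ of the $b_{\mathcal C}$ are non-zero at any $\xi\ne0$. By Lemma~\ref{lem:cutoff} they are uniformly bounded on $L^q$ for each $1<q<\infty$. We apply Lemma~\ref{lem:overlap} with $q=\max(p,2m/\eps)$ and obtain
$$\Big(\sum_{\mathcal C}\|b_{\mathcal C}(D)f\|_p^p\Big)^{1/p}\le Ch^{-4^m\eps}\|f\|_p.$$
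Summing over $\Pi$ in \eqref{eq:high} bounds the operator by $Ch^{-(4^m+1)\eps}$. As $\eps$ is arbitrary, this closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi(V)=\sum_je^{z_j}w_j$ be the given Pl\"ucker vector of $V$. We divide $\Omega$ into $\binom nk$ parts according to which coordinate of $\pi(V)$ is largest in absolute value. After permuting the coordinates of $\R^n$, we may assume that it is always $\pi_{1\dots k}$. Then $V=\{(y,A_Vy):y\in\R^k\}$. Each entry of $A_V$ is, up to a fixed sign, a fixed coordinate of $\pi(V)$ divided by $\pi_{1\dots k}(V)$. In particular the entries are at most $1$ in absolute value. Polar coordinates in $y$ give
$$\cM_\Omega f\le C\int_{S^{k-1}}\sup_{V\in\Omega}\cM_{(\omega,A_V\omega)}f\,d\omega.$$

For fixed $\omega$, the vector $\pi_{1\dots k}(V)\cdot(\omega,A_V\omega)$ equals $L_\omega\pi(V)$, where $L_\omega$ is a linear map from $\bigwedge^k\R^n$ to the space $\R\omega\times\R^{n-k}$. So this vector has the form $\sum_je^{z_j}L_\omega w_j$, and it lies in a fixed space of dimension $n-k+1\le p$. We apply Proposition~\ref{prop:lines} on each translate of that space. Its constant does not depend on $\omega$, so Fubini's theorem and Minkowski's inequality give the required bound.

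For the last statement let $\Omega$ be $O(1/H)$-dense in $\Gr(\R^n,k)$. Let $f$ be the indicator function of the set of $(x',x'')\in\R^{k-1}\times\R^{n-k+1}$ with $|x'|\le10$ and $|x''|\le C/H$, for a large constant $C$. Given $x$ with $|x'|\le1\le|x''|\le2$, choose $V\in\Omega$ within $O(1/H)$ of $\R^{k-1}\times\R x''$. The average of $f$ over $x+B_V(3)$ is at least $c/H$. Hence the $L^p$ norm of $\cM_\Omega$ is at least
\begin{equation}\label{eq:lower}
cH^{(n-k+1)/p-1},
\end{equation}
which is a positive power of $H$ when $p<n-k+1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:equi} and~\ref{thm:sets}]
We may assume that $H$ is large. For $p\ge n$ the upper bound in Theorem~\ref{thm:equi} is the case $k=1$ of Theorem~\ref{thm:main}.

Let $1<q<p<n$. Bounding the supremum over directions by an $\ell^q$ sum shows that the $L^q$ norm is at most $C_qH^{(n-1)/q}$. We linearize the maximal operator and interpolate between $L^q$ and $L^n$. This gives the exponent $(n-1)(1-\theta)/q+\eps$, where $1/p=(1-\theta)/q+\theta/n$. As $q\to1$ it tends to $n/p-1+\eps$. The exponent is optimal by \eqref{eq:lower} and because the norm is at least $1$.

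Theorem~\ref{thm:sets} follows from the case $p=n$ and Chebyshev's inequality, since $\cM_{\Omega_H}\mathbf 1_E\ge\lambda$ on $F$.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm-low-app}}\label{sec:app}
\makeatletter\def\@currentlabel{\ref{thm:low}}\makeatother\label{thm-low-app}

We may assume $\eps<1/2$. Let $\Phi_\delta(y)=\delta^{-n}(1+|y|/\delta)^{-n-1}$. We start with a single scale.

\begin{lem}\label{lem:single}
For $0<\delta\le1$ we have $\big\|\sup_{|v|\le L}|T_{v,1}P_{1/\delta}g|\big\|_p\le C\delta^{-\eps}\|g\|_p$.
\end{lem}
\begin{proof}
Let $G=\Phi_\delta*|g|$, so that $\|G\|_p\le C\|g\|_p$. Then $|P_{1/\delta}g(y)|$ is at most a constant times the average of $G$ over $B(y,\delta)$. As $\psi\le C\sum_{a\ge0}2^{-3a}\mathbf 1_{[-2^a,2^a]}$, we get
$$|T_{v,1}P_{1/\delta}g(x)|\le C\sum_{a\ge0}2^{-2a}\cdot\frac1{2^a\delta^n}\int_{-2^a}^{2^a}\int_{B(x-tv,\delta)}G(y)\,dy\,dt.$$
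The expression after $2^{-2a}$ is at most a constant times the average of $G$ over a tube centered at $x$. This tube has radius $\delta$, and its length is a number $2^b\delta$, with $b\ge1$ an integer, comparable to $2^a|v|+\delta$. For fixed $a$ there are $O(1+a+\log(L/\delta))$ possible lengths. For each of them, Theorem~\ref{thm:nik} and scaling bound the supremum over tubes in $L^p$ by $C(2^aL/\delta)^{\eps/2}\|G\|_p$. Summing over the lengths and over $a$ proves the lemma.
\end{proof}

Write $\eta=2^{-J}$ and $Q_\kappa=P_\kappa-P_{\kappa/2}$. Then
$$P_{1/(r\eta)}=P_{1/r}+\sum_{j=1}^JQ_{2^j/r}.$$
For $|v|\le L$ the kernel of $T_{v,r}P_{1/r}$ is at most $C\Phi_r$ in absolute value. So the first term is bounded by $C\cM f$.

For the other terms we have $Q_\kappa=P_{2\kappa}Q_\kappa$. We bound the supremum over $r$ by an $\ell^p$ sum and apply Lemma~\ref{lem:single} at scale $r$, with $\delta=2^{-j-1}$. This gives
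$$\Big\|\sup_{|v|\le L}\ \sup_{r\in2^\Z}|T_{v,r}Q_{2^j/r}f|\Big\|_p^p\le C2^{jp\eps}\sum_{r\in2^\Z}\|Q_{2^j/r}f\|_p^p\le C2^{jp\eps}\|f\|_p^p.$$
The last inequality holds for $p\ge2$, by interpolation between $L^2$ and $L^\infty$. Taking $p$th roots and summing over $j\le J$ completes the proof. \qed

\end{document}
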